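\documentclass[11pt,a4paper]{article}

\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[margin=2.5cm,includefoot,footskip=30pt]{geometry}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumerate}
\usepackage{cite}
\usepackage{hyperref}
\usepackage{cleveref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{construction}[theorem]{Construction}
\newtheorem{remark}[theorem]{Remark}

\def\on{\operatorname}
\newcommand{\D}{\mathcal{D}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\Lie}{\on{Lie}}
\newcommand{\End}{\on{End}}
\newcommand{\Hom}{\on{Hom}}
\newcommand{\ob}{\on{ob}}
\newcommand{\eps}{\varepsilon}
\newcommand{\beps}{\bar{\varepsilon}}

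\title{Wild group quotients and the liftability of Fourier--Mukai partners}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\maketitle

\begin{abstract}
We show that liftability to characteristic zero is not a derived invariant. In every characteristic $p>0$, we construct two derived equivalent smooth projective varieties with trivial canonical bundle, of which the first lifts to characteristic zero, while the second lifts to no ring in which $p\neq 0$. Both derived categories are the group quotient of a single categorical action, by a group whose order is divisible by $p$. We also give a counterexample for projective lifts to the Witt vectors. Finally, we prove that liftability modulo $p^2$ is a derived invariant if $p$ is odd.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsubsection*{Lifts of varieties and of their derived categories}

Let $k$ be an algebraically closed field of characteristic $p>0$ and $W$ its ring of Witt vectors. A smooth projective variety over $k$ need not come from characteristic zero \cite{Ser61}. Lifting is nevertheless one of the main tools in the study of derived equivalences over $k$, see for instance \cite{LO15,Kur24,Moo26}. This raises a basic question: if $X$ and $Y$ are derived equivalent and $X$ lifts to characteristic zero, does $Y$ lift as well?

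For finite dimensional algebras the answer is yes, since tilting complexes lift \cite{Ric91}. For varieties, a lift of $X$ provides a lift of the category $\D^b(Y)$, and one asks whether there must also be a commutative lift. We show that this fails in every characteristic.

\begin{theorem}\label{thm:main}
For every prime $p$, there exist smooth projective varieties $X$ and $Y$ over $k$ with trivial canonical bundles, satisfying the following.
\begin{enumerate}[(1)]
\item There is a $k$-linear exact equivalence $\D^b(X)\simeq \D^b(Y)$.
\item $X$ lifts to a smooth projective scheme over $W[\sqrt{-p}]$.
\item If $Y$ lifts to a Noetherian local ring $R$ with residue field $k$, then $p=0$ in $R$.
\end{enumerate}
If $p\geq 5$ and no condition is imposed on the canonical bundles, one can achieve (1)--(3) in dimension $p+1$.
\end{theorem}

Part (3) applies to Artin rings, so that $Y$ also has no formal lift to characteristic zero, however ramified. Changing the birational model does not help:

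\begin{corollary}\label{cor:birational}
For every prime $p$, there exists a smooth projective variety $Y$ over $k$ whose derived category lifts to a smooth and proper $W[\sqrt{-p}]$-linear category, but such that no smooth proper variety birational to $Y$ lifts to a Noetherian local ring in which $p\neq 0$.
\end{corollary}

\subsubsection*{Group quotients in the modular case}

We treat group quotients as colimits over $BG$, as in the description of skew group algebras by Christ \cite{Chr25}, which places no restriction on the characteristic. For a free action of a finite group $G$ on a variety $V$, \'etale descent and \cite[Lem.~2.7]{Chr25} identify the derived category of $V/G$ with the group quotient of the derived category of $V$. This quotient depends only on the categorical action. The lifts of $V/G$, on the other hand, are the lifts of $V$ together with its geometric action. We therefore look for one categorical action with two geometric models, only one of which lifts.

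The two models are the abelian varieties
\[ N\times N^{(p)}\qquad\text{and}\qquad N\times (N^{(p)})^\vee\,,\]
where $N$ is a superspecial abelian variety with an action of $G$. They are related by the Fourier--Mukai transform in the second factor. The first one always lifts together with its action, although its factors in general do not, see \Cref{prop:lift}. For a suitable $N$, a relation in the group ring of $G$ forces $p$ to annihilate the Lie algebra of any equivariant lift of the second one. To make the actions free, we multiply with an auxiliary ordinary abelian variety.

It is essential that $p$ divides the order of $G$, since actions of groups of order prime to $p$ on abelian varieties always lift formally.

\subsubsection*{Unramified lifts}

The lift in \Cref{thm:main} is ramified. In \Cref{sec:unramified}, we show that this cannot be avoided:

\begin{theorem}\label{thm:W2}
Let $p$ be odd and let $X,Y$ be smooth projective varieties over $k$ with a $k$-linear exact equivalence $\D^b(X)\simeq\D^b(Y)$. Then $X$ lifts to $W/p^2$ if and only if $Y$ does.
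\end{theorem}

Nevertheless, a projective lift of $X$ over $W$ does not guarantee an algebraic lift of $Y$:

\begin{theorem}\label{thm:algebraic}
For every prime $p$, there exist derived equivalent smooth projective varieties $X$ and $Y$ over $k$ with trivial canonical bundles, such that $X$ lifts to a smooth projective scheme over $W$, while $Y$ lifts to no Noetherian local ring in which $p$ is not nilpotent. The variety $Y$ lifts to a smooth formal scheme over $W$.
\end{theorem}

We do not decide whether the existence of a formal lift over $W$ is a derived invariant, nor whether \Cref{thm:W2} holds for $p=2$.

\subsection*{Comparison with previous results}

\subsubsection*{Derived equivalences in positive characteristic}

The known results on liftability point in the positive direction. Fourier--Mukai partners of K3 surfaces in odd characteristic are K3 surfaces \cite{LO15}, and those of abelian varieties are abelian varieties \cite{Kur24}, so that they lift. For a class of ordinary Calabi--Yau varieties and $p>2$, derived equivalences extend to the canonical lifts \cite[Prop.~5.1]{Moo26}. We know of no earlier pair of derived equivalent varieties of which exactly one lifts.

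The closest previous work is by Addington--Bragg \cite{AB23}, who show that Hodge numbers are not derived invariants in characteristic $3$, and especially the appendix by Petrov, who shows this for every $p$. Petrov compares quotients built from an abelian variety and from its dual, for a group of order prime to $p$. The use of such pairs of quotients is thus due to him. He obtains their derived equivalence from Mukai's theorem for abelian schemes, which would also yield \Cref{prop:equivalence}. Both of his varieties lift formally to $W$. Our \Cref{thm:algebraic} combines his observation that the Lie algebras of an abelian variety and of its dual can be different representations with Zarhin's trick. \Cref{thm:main} rests on a different obstruction.

\subsubsection*{Sources of the methods}

Obstructing lifts with a wild group action goes back to Serre \cite{Ser61}, and obstructions of Lie type for abelian varieties with endomorphisms are studied in \cite{CCO14}. \Cref{lem:surface} is modeled on the singular points of Drinfeld's moduli space of special formal modules \cite{Dri76}, see also \cite{Rib89}. The curves in \Cref{constr:J} are those of Roquette \cite{Roq70}. For groups of invertible order, the descent of Fourier--Mukai equivalences to equivariant categories is treated in \cite{Plo07}. The proof of \Cref{thm:W2} adapts the Atiyah class arguments of Toda \cite{Tod09} and Huybrechts--Thomas \cite{HT10}.

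\section*{Preliminaries}

All groups are finite. All local rings are Noetherian with residue field $k$. The complete ones, including the Artin rings, are canonically $W$-algebras. We write $[\theta]\in W$ for the Teichm\"uller lift of $\theta\in k$, and set $S=W[\sqrt{-p}]$.

\begin{itemize}
\item We denote by $\D(V)$ the derived $\infty$-category of quasi-coherent sheaves on $V$. It is an object of the $\infty$-category $\on{LinCat}_k$ of $k$-linear presentable $\infty$-categories. If $V$ is smooth and projective, its compact objects form $\D^b(V)$.

\item A lift of a smooth proper variety to a local ring $R$ is a smooth proper $R$-scheme with this special fiber. If $p\neq 0$ in $R$, then $p\neq0$ in some Artin quotient of $R$, by Krull's intersection theorem.

\item Let $f\colon Y'\to Y$ be a morphism of smooth proper varieties with $f_*\cO_{Y'}=\cO_Y$ and $R^1f_*\cO_{Y'}=0$. If $\mathcal{Y}'$ is a lift of $Y'$ to an Artin ring, then $(Y,f_*\cO_{\mathcal{Y}'})$ is a lift of $Y$, see \cite[Thm.~3.1]{CvS09}.

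\item A lift of an abelian variety to a complete local ring becomes an abelian scheme after lifting the origin. This follows from \cite[Prop.~6.15]{MFK94} and Grothendieck's existence theorem. Each automorphism of the underlying scheme is a group automorphism followed by a translation \cite[Cor.~6.4]{MFK94}. An action of a group $G$ thus induces an action by group automorphisms, called its \emph{linear part}. We call the action \emph{linear} if it equals its linear part. Given a linear action on $A$, we let $g\in G$ act on the dual $A^\vee$ as $(g^{-1})^\vee$ and on the Frobenius twist $A^{(p)}$ as $g^{(p)}$. The relative Frobenius $F\colon A\to A^{(p)}$ is equivariant.

\item Let $\Gamma$ be a $p$-divisible group over an Artin ring $R$. Then $\Lie(\Gamma)$ is a finite free $R$-module, and the reduction map $\End(\Gamma)\to\End(\Gamma_k)$ is injective \cite[Lem.~1.1.3]{Kat81}. We refer to the latter as rigidity. The quotient of the connected part of $\Gamma$ by its multiplicative part is a $p$-divisible group, called the local-local part. It is functorial in $\Gamma$ and compatible with reduction.

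\item An abelian variety $A$ is superspecial if it is a product of supersingular elliptic curves. This is equivalent to $\ker(F^2)=A[p]$, and for Jacobians to the vanishing of the Cartier operator on regular differentials \cite{Oor75}. If $A$ is superspecial of dimension $g\geq 2$, then $A\simeq E^g$ for every supersingular elliptic curve $E$ \cite[Thm.~3.5]{Shi79}.
\end{itemize}

\section{Group quotients of abelian varieties}\label{sec:quotients}

In this section, $G$ is an arbitrary finite group. Its order may be divisible by $p$.

\subsection{Derived categories of free quotients}

A $G$-action on $\mathcal{C}\in\on{LinCat}_k$ is a functor $BG\to\on{LinCat}_k$ with value $\mathcal{C}$. We write $\mathcal{C}^G$ for its limit and $\mathcal{C}_G$ for its colimit, the group quotient. There is always an equivalence $\mathcal{C}_G\simeq\mathcal{C}^G$, see \cite[Lem.~2.7]{Chr25}.

\begin{lemma}\label{lem:descent}
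Let $G$ act freely on a smooth projective variety $V$. Then $V/G$ is smooth and projective, and $\D(V/G)\simeq \D(V)_G$.
\end{lemma}

\begin{proof}
The morphism $V\to V/G$ is a finite \'etale $G$-cover of a projective variety. By \'etale descent, we have $\D(V/G)\simeq\D(V)^G\simeq\D(V)_G$.
\end{proof}

\begin{remark}
The variety $V$ has a $G$-linearized compact generator, given by a sum of powers of a linearized very ample line bundle. The group $G$ acts on its derived endomorphism algebra $\mathcal{R}$. By \cite[Thm.~1.2]{Chr25}, the category $\D(V/G)$ is the derived category of the skew group algebra $\mathcal{R}G$. In these terms, the equivalences below are Morita equivalences between skew group algebras.
\end{remark}

\begin{lemma}\label{lem:mukai}
Let $G$ act linearly on an abelian variety $A$. The Fourier--Mukai transform extends to an equivalence $\D(A)\simeq\D(A^\vee)$ in $\on{Fun}(BG,\on{LinCat}_k)$.
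\end{lemma}

\begin{proof}
Let $\mathcal{P}$ be the Poincar\'e bundle on $A\times A^\vee$, trivialized at the origin. For each $g\in G$, there is a unique isomorphism $g^*\mathcal{P}\simeq\mathcal{P}$ preserving the trivialization. By uniqueness, these isomorphisms form a linearization, so that $\mathcal{P}$ defines an object of $\D(A\times A^\vee)^G$. Tensoring with $\mathcal{P}$ is hence a morphism in $\on{Fun}(BG,\on{LinCat}_k)$. The same holds for the pullback and the pushforward along the two equivariant projections. The composite is an equivalence on underlying $\infty$-categories by \cite[Thm.~2.2]{Muk81}, and thus an equivalence of $G$-actions.
\end{proof}

\begin{proposition}\label{prop:equivalence}
Let $G$ act linearly on an abelian variety $A$ and freely on a smooth projective variety $Z$. There is a $k$-linear equivalence
\[ \D^b\big((A\times Z)/G\big)\simeq \D^b\big((A^\vee\times Z)/G\big)\,.\]
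\end{proposition}

\begin{proof}
The equivalence $\D(A\times Z)\simeq\D(A)\otimes\D(Z)$ of \cite[Thm.~1.2]{BFN10} is natural in $A$ and $Z$. By \Cref{lem:mukai}, the $G$-actions on $\D(A\times Z)$ and $\D(A^\vee\times Z)$ are therefore equivalent, and so are their group quotients. We conclude by applying \Cref{lem:descent} and passing to compact objects.
\end{proof}

\subsection{Lifts of free quotients}

\begin{construction}\label{constr:Z}
Let $\mathcal{E}_0$ be the canonical lift to $W$ of an ordinary elliptic curve. Its $p$-divisible group is $\mu_{p^\infty}\times\mathbb{Q}_p/\ZZ_p$. For each prime $\ell$, including $\ell=p$, it thus has a section of order $\ell$ whose reduction also has order $\ell$.

We let each subgroup $H\subset G$ of prime order act on $\mathcal{E}_0$ through translations by the multiples of such a section. Consider the scheme $\mathcal{E}_0^{H,G}\simeq\mathcal{E}_0^{[G:H]}$ of maps $f\colon G\to\mathcal{E}_0$ satisfying $f(hx)=h.f(x)$ for all $h\in H$. The group $G$ acts on it by $(g.f)(x)=f(xg)$. We set
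\[ \mathcal{Z}_G=\prod_{H}\mathcal{E}_0^{H,G}\,,\]
and denote the special fiber by $Z_G$. It is an ordinary abelian variety.

An element $h\in H\setminus\{e\}$ satisfies $(h.f)(e)=h.f(e)\neq f(e)$, and hence has no fixed points. Every nontrivial element of $G$ has a power of prime order, so $G$ acts freely on $\mathcal{Z}_G$. The linear part of the action permutes the factors $\mathcal{E}_0$.

Given an abelian variety $A$ with a linear $G$-action, we define
\[ V_G(A)=(A\times Z_G)^{|G|}\qquad\text{and}\qquad Q_G(A)=V_G(A)/G\,,\]
using the diagonal action.
\end{construction}

\begin{proposition}\label{prop:Q}
Let $A,A_1,A_2$ be abelian varieties with linear $G$-actions.
\begin{enumerate}[(1)]
\item $Q_G(A)$ is a smooth projective variety with trivial canonical bundle.
\item $Q_G(A_1\times A_2)$ and $Q_G(A_1\times A_2^\vee)$ are derived equivalent.
\item Let $R$ be an Artin ring or a complete discrete valuation ring. If $A$ lifts with its action to an abelian scheme over $R$, then $Q_G(A)$ lifts to $R$. If $R$ is a discrete valuation ring, this lift is projective.
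\item If $Q_G(A)$ lifts to a complete local ring $R$, then $V_G(A)$ lifts to an abelian scheme over $R$, together with the linear part of its $G$-action.
\end{enumerate}
\end{proposition}

\begin{proof}
The group $G$ acts on the volume forms of $A\times Z_G$ through a character, whose $|G|$-th power is trivial. A volume form on $V_G(A)$ is thus invariant and descends to $Q_G(A)$, showing (1). Part (2) is \Cref{prop:equivalence}, applied to the abelian variety $A_2^{|G|}$ and the free $G$-variety $V_G(A_1)$.

For (3), let $\mathcal{A}$ be the given lift. Then $G$ acts freely on $(\mathcal{A}\times_W\mathcal{Z}_G)^{|G|}$. The quotient exists, since every orbit is contained in an affine open subset. It is smooth and proper, with special fiber $Q_G(A)$. Abelian schemes over a discrete valuation ring are projective, and so are their quotients by finite groups.

For (4), let $\mathcal{Q}$ be a lift of $Q_G(A)$. Restriction to the special fiber is an equivalence between the categories of finite \'etale covers \cite[Thm.~X.2.1]{SGA1}. Hence $V_G(A)\to Q_G(A)$ extends to a $G$-cover $\mathcal{V}\to\mathcal{Q}$. After lifting the origin, $\mathcal{V}$ is an abelian scheme, and we pass to the linear part of the action.
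\end{proof}

\section{Wild actions on superspecial abelian varieties}\label{sec:wild}

In \Cref{subsec:lift}, we lift $N\times N^{(p)}$ for an arbitrary action on a superspecial abelian variety $N$. In \Cref{subsec:obstruction}, we describe an obstruction to lifting. The two are combined in \Cref{subsec:counterexample} and \Cref{subsec:lowdim}.

\subsection{Lifting the product with the Frobenius twist}\label{subsec:lift}

\begin{lemma}\label{lem:surface}
There exists a supersingular elliptic curve $E$, with endomorphism ring $O$, such that $E\times E^{(p)}$ lifts with its diagonal $O$-action to an abelian scheme over $S$.
\end{lemma}

\begin{proof}
The prime $p$ ramifies in $K=\mathbb{Q}(\sqrt{-p})$, so that $K$ embeds into the quaternion algebra ramified at $p$ and $\infty$. We choose a maximal order $O$ containing the ring of integers $O_K$. By Deuring's theorem, $O=\End(E)$ for a supersingular elliptic curve $E$. This curve lifts with its $O_K$-action to an elliptic curve $\mathcal{E}$ over $S$, its canonical lift in the sense of \cite{Gro86}.

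As a right $O_K$-module, $O$ is projective of rank two. Serre's tensor construction \cite[\S 1.7.4]{CCO14} thus yields an abelian surface
\[ \mathcal{B}_0=O\otimes_{O_K}\mathcal{E}\]
over $S$ with a left $O$-action. Its special fiber is $B_0=O\otimes_{O_K}E$.

The endomorphism $\sqrt{-p}$ of $E$ is inseparable of degree $p$. Hence $\sqrt{-p}=u\circ F$ for an isomorphism $u\colon E^{(p)}\to E$. Both $\sqrt{-p}$ and $F$ are $O_K$-linear, and therefore so is $u$. We obtain an $O$-linear homomorphism
\[ \Phi\colon B_0\longrightarrow E\times E^{(p)},\qquad a\otimes x\mapsto \big(a(x),\,a^{(p)}(u^{-1}x)\big)\,.\]
The ring $O$ acts on $\Lie(E)$ through a homomorphism $\iota\colon O\to k$ with image $\FF_{p^2}$, and on $\Lie(E^{(p)})$ through $\iota^p$. The differential of $\Phi$ is thus given by
\[ O\otimes_{O_K}\Lie(E)\longrightarrow \Lie(E)\oplus\Lie(E^{(p)}),\qquad a\otimes v\mapsto\big(\iota(a)\,v,\ \iota(a)^p\,du^{-1}(v)\big)\,.\]
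Since $\iota\neq\iota^p$, this map is surjective. It follows that $\Phi$ is an \'etale isogeny. As $B_0$ is supersingular, the order $n$ of $\ker(\Phi)$ is prime to $p$. The kernel therefore lifts uniquely to a subgroup of the finite \'etale group scheme $\mathcal{B}_0[n]$, and this subgroup is $O$-stable. The quotient of $\mathcal{B}_0$ by it is the desired lift.
\end{proof}

\begin{proposition}\label{prop:lift}
Let $G$ act linearly on a superspecial abelian variety $N$ of dimension $g\geq 2$. Then $N\times N^{(p)}$ lifts with its $G$-action to an abelian scheme over $S$.
\end{proposition}

\begin{proof}
Let $E$ and $O$ be as in \Cref{lem:surface}, and let $\mathcal{B}$ be the lift of $E\times E^{(p)}$. After choosing an isomorphism $N\simeq E^g$, the action is given by a homomorphism $G\to\on{GL}_g(O)$. The same matrices describe the action on $N\times N^{(p)}\simeq(E\times E^{(p)})^g$, and they also act on $\mathcal{B}^g$.
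\end{proof}

\subsection{An obstruction from the Lie algebra}\label{subsec:obstruction}

\begin{construction}\label{constr:J}
We define a principally polarized abelian variety $J$, a group $G_0$ acting linearly on $J$ and preserving the polarization, and an element $t\in G_0$ of order prime to $p$.
\begin{itemize}
\item Let $p$ be odd. We choose $\eta\in k$ such that $\eta^2$ generates $\FF_p^\times$. Note that $\eta^{p-1}=-1$ and that $\eta$ has order $2p-2$. Let $J$ be the Jacobian of the smooth projective curve $y^2=x^p-x$, which has genus $(p-1)/2$. Let $G_0$ be generated by the automorphisms
\[ \sigma(x,y)=(x+1,y)\,,\qquad t(x,y)=(\eta^2x,\eta y)\,.\]
They satisfy $t\sigma t^{-1}=\sigma^{\eta^2}$.
\item Let $p=2$. Let $J$ be the supersingular elliptic curve $y^2+y=x^3$, whose endomorphism ring is the order of Hurwitz quaternions. Let $G_0$ be its group of $24$ units and $t=(-1+i+j+ij)/2$, which has order $3$.
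\end{itemize}
We denote by $\Lambda$ the image of $\ZZ_p[G_0]$ in $\End(J[p^\infty])$, and by $I\subset k^\times$ the set of eigenvalues of $t$ on $\Lie(J)$. The eigenvalues on $\Lie(J^{(p)})$ form the set $I^p=\{\theta^p\mid\theta\in I\}$.
\end{construction}

\begin{lemma}\label{lem:J}~
\begin{enumerate}[(1)]
\item We have $I\cap I^p=\emptyset$, and $J$ is superspecial.
\item Let $R$ be an Artin ring and $L\neq 0$ a finite free $R$-module with an $R$-linear action of $\Lambda$. Suppose that all eigenvalues of $t$ on $L\otimes_Rk$ lie in $I$. Then $p=0$ in $R$.
\item If $p$ is odd, it suffices in (2) that all eigenvalues are odd powers of $\eta$ different from $\eta^p$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since the order of $t$ is prime to $p$, a module $L$ as in (2) or (3) decomposes into free summands $L_\theta$ on which $t$ acts as $[\theta]$. The summand $L_\theta$ vanishes unless $\theta$ is an eigenvalue on $L\otimes_Rk$.

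We first treat the case that $p$ is odd. The regular differentials on the curve have the basis $x^n\,dx/y$ with $0\leq n\leq (p-3)/2$, on which $t^*$ acts by $\eta^{2n+1}$. The action of $t$ on $\Lie(J)$ is the transpose of $t^*$. Using that $\theta^p=-\theta$ for every odd power $\theta$ of $\eta$, we find
\begin{equation}\label{eq:I}
I=\{\eta,\eta^3,\dots,\eta^{p-2}\}\,,\qquad I^p=\{\eta^p,\eta^{p+2},\dots,\eta^{2p-3}\}\,.
\end{equation}
These sets are disjoint. The Cartier operator commutes with $t^*$ and maps the $\theta$-eigenspace to the eigenspace for $\theta^{1/p}=\theta^p$. It hence vanishes, which shows (1).

By \eqref{eq:I}, part (2) follows from (3). The quotient of the curve by $\sigma$ is the projective line with coordinate $y$, so that $1+\sigma+\dots+\sigma^{p-1}=0$ on $J$. The subring $\ZZ_p[\sigma]\subset\Lambda$ is thus a copy of $\ZZ_p[\zeta_p]$. This ring has a uniformizer $\varpi$ with $\varpi^{p-1}=-p$, and the automorphism $\zeta_p\mapsto\zeta_p^a$ maps $\varpi$ to $[a]\varpi$. Therefore
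\begin{equation}\label{eq:varpi}
t\varpi=[\eta^2]\,\varpi t\quad\text{in }\Lambda\,.
\end{equation}
It follows that $\varpi L_\theta\subset L_{\eta^2\theta}$. Multiplication by $\eta^2$ permutes the $p-1$ odd powers of $\eta$ cyclically, and $L_{\eta^p}=0$. Hence $\varpi^{p-1}$ annihilates $L$. Since $L$ is free and nonzero, we obtain $p=0$ in $R$.

Now let $p=2$. Then $t^2+t+1=0$, so that $I=\{\theta\}$ for a primitive third root of unity $\theta$. This shows (1). The element $\varpi=i-j\in\Lambda$ satisfies $\varpi^2=-2$ and $\varpi t=t^{-1}\varpi$. On $L=L_\theta$, the second relation reads $([\theta]-[\theta]^{-1})\varpi=0$. The first factor is a unit, so $\varpi$ annihilates $L$, and $2=0$ in $R$.
\end{proof}

\subsection{The counterexample}\label{subsec:counterexample}

The variety $J$ is equivariantly isomorphic to its dual. We break this symmetry with an auxiliary cyclic group.

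\begin{construction}\label{constr:N}
Let $C$ be a cyclic group of order $p^3-1$ and $\chi\colon C\to k^\times$ a faithful character. The group $G=G_0\times C$ acts linearly on the superspecial abelian variety $B=J\otimes\ZZ[C]\simeq J^{|C|}$. It preserves the product polarization, so that $B\simeq B^\vee$ equivariantly.

The idempotents of $\ZZ_p[C]$ correspond to the sets of characters $C\to k^\times$ which are stable under $p$-th powers. Let $\eps$ and $\beps$ be the idempotents corresponding to
\[ \{\chi^{-1},\chi^{-p},\chi^{-p^2}\}\qquad\text{and}\qquad\{\chi,\chi^p,\chi^{p^2}\}\,,\]
respectively. They are central in $\ZZ_p[G]$ and are exchanged by the inversion of $C$. Since $p^3-1$ divides none of $2,p+1,p^2+1$, the two sets are disjoint, meaning that $\eps\beps=0$.

The idempotent $\eps$ acts on $B[p^\infty]$ and on its subgroup $\ker(F)$. We define
\[ N=B/\eps\ker(F)\,,\qquad \Gamma=\beps B[p^\infty]\,.\]
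Both inherit an action of $G$.
\end{construction}

We have $\Lie(\Gamma)\simeq\Lie(J)\otimes\beps k[C]$. The set of eigenvalues of $t$ is thus $I$ on $\Lie(\Gamma)$, and $I^p$ on $\Lie(\Gamma^{(p)})$. Further, $\ZZ_p[G_0]$ acts on $\Gamma$ through $\Lambda$, since $\Gamma$ is a $G_0$-stable summand of $J[p^\infty]^{|C|}$.

\begin{lemma}\label{lem:N}
The abelian variety $N$ is superspecial, and there are $G$-equivariant isomorphisms
\[ \beps N[p^\infty]\simeq\Gamma\,,\qquad \beps (N^{(p)})^\vee[p^\infty]\simeq\Gamma\,,\qquad \beps N^\vee[p^\infty]\simeq\Gamma^{(p)}\,.\]
\end{lemma}

\begin{proof}
By construction, we have
\[ N[p^\infty]\simeq(1-\eps)B[p^\infty]\oplus\eps B^{(p)}[p^\infty]\,.\]
The condition that $\ker(F^2)$ is the $p$-torsion holds for both summands, so $N$ is superspecial. The first isomorphism follows from $\eps\beps=0$.

Let $U$ be any abelian variety with a linear $G$-action. Then $\beps$ acts on $U^\vee[p^\infty]$ as the dual of $\eps$, so that $\beps U^\vee[p^\infty]$ is the Serre dual of $\eps U[p^\infty]$. Since $B$ is superspecial, there is an equivariant isomorphism $B^{(p^2)}\simeq B/B[p]\simeq B$, and hence
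\[ \eps N^{(p)}[p^\infty]\simeq\eps B^{(p^2)}[p^\infty]\simeq\eps B[p^\infty]\,.\]
Dualizing and using $B^\vee\simeq B$ gives the second isomorphism. In the same way, the third follows from $\eps N[p^\infty]\simeq\eps B^{(p)}[p^\infty]$ and $(B^{(p)})^\vee\simeq B^{(p)}$.
\end{proof}

\begin{proof}[Proof of \Cref{thm:main}, first part.]
With $G$ and $N$ as in \Cref{constr:N}, we set
\[ A=N\times N^{(p)}\,,\quad A'=N\times(N^{(p)})^\vee\,,\qquad X=Q_G(A)\,,\quad Y=Q_G(A')\,.\]
By \Cref{prop:Q}, these varieties have trivial canonical bundles and are derived equivalent. By \Cref{prop:lift} and \Cref{prop:Q}(3), $X$ lifts to a smooth projective scheme over $S$.

It remains to show (3), for which we may assume that $R$ is an Artin ring. Suppose that $Y$ lifts to $R$. By \Cref{prop:Q}(4), the abelian variety $V_G(A')$ lifts to an abelian scheme $\mathcal{V}$ over $R$, together with its linear $G$-action. Let $\mathcal{H}$ be the local-local part of $\mathcal{V}[p^\infty]$. Since $A'$ is supersingular and $Z_G$ is ordinary, $\mathcal{H}$ is an equivariant lift of $A'[p^\infty]^{|G|}$. By \Cref{lem:N}, the summand $\beps\mathcal{H}$ is an equivariant lift of $\Gamma^{2|G|}$.

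The ring $\ZZ_p[G_0]$ acts on $\Gamma$ through $\Lambda$. By rigidity, it also acts on $\beps\mathcal{H}$ through $\Lambda$. Hence $L=\Lie(\beps\mathcal{H})$ is a nonzero free $R$-module with an action of $\Lambda$, and the eigenvalues of $t$ on $L\otimes_Rk$ lie in $I$. By \Cref{lem:J}(2), we have $p=0$ in $R$.
\end{proof}

\begin{proof}[Proof of \Cref{cor:birational}.]
Let $X$ and $Y$ be as in the preceding proof. The perfect complexes on the lift of $X$ form a smooth and proper $S$-linear category lifting $\D^b(X)\simeq\D^b(Y)$.

Let $Y'$ be a smooth proper variety birational to $Y$. By the birational invariance of the fundamental group \cite[Cor.~X.3.4]{SGA1}, there is an \'etale $G$-cover $V'\to Y'$ with an equivariant birational map to $V_G(A')$. A rational map from a smooth variety to an abelian variety is a morphism. Passing to quotients, we obtain a birational morphism $f\colon Y'\to Y$. It satisfies $f_*\cO_{Y'}=\cO_Y$, and its higher direct images $R^if_*\cO_{Y'}$ vanish by \cite{CR11}. Every lift of $Y'$ to an Artin ring thus induces a lift of $Y$, so that $p=0$ in this ring.
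\end{proof}

\subsection{Example: Varieties of dimension $p+1$}\label{subsec:lowdim}

For $p\geq 5$, the group $C$ is not needed. We can also replace $Z_G$ by a surface, at the cost of a nontrivial canonical bundle.

\begin{proof}[Proof of \Cref{thm:main}, second part.]
Let $p\geq 5$. The subgroup $\ker(1-\sigma)\subset J$ is $G_0$-stable, and equals the kernel of $\varpi$ on $J[p^\infty]$. We set $M=J/\ker(1-\sigma)$, which has dimension $(p-1)/2\geq 2$. The isogeny $\varpi$ induces an isomorphism $M[p^\infty]\simeq J[p^\infty]$, so that $M$ is superspecial. By \eqref{eq:varpi}, this isomorphism identifies the action of $t$ on $M[p^\infty]$ with
\[ \varpi t\varpi^{-1}=[\eta^2]^{-1}t\,.\]
The eigenvalues of $t$ on $\Lie(M)$ and on $\Lie((M^{(p)})^\vee)$ are therefore
\[ \eta^{-2}I=\{\eta^{-1},\eta,\dots,\eta^{p-4}\}\qquad\text{and}\qquad \eta^2I^p=\{\eta^{p+2},\eta^{p+4},\dots,\eta^{2p-1}\}\,,\]
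respectively. Since $p\geq5$, neither set contains $\eta^p$.

By the Godeaux--Serre construction \cite[\S 20]{Ser58}, for large $n$ there is a smooth complete intersection surface $Z\subset\mathbb{P}(k[G_0]^{\oplus n})$, cut out by invariant forms, on which $G_0$ acts freely. The group permutes the monomials, so these forms lift to invariant forms over $W$. Hence $Z$ lifts to a smooth projective $W$-scheme with a free action. Note that $H^1(Z,\cO_Z)=0$. We set $A'=M\times(M^{(p)})^\vee$ and
\[ X=(M\times M^{(p)}\times Z)/G_0\,,\qquad Y=(A'\times Z)/G_0\,.\]
These varieties have dimension $p+1$ and are derived equivalent by \Cref{prop:equivalence}. By \Cref{prop:lift}, $X$ lifts to a smooth projective scheme over $S$.

A lift of $Y$ to an Artin ring $R$ induces an equivariant lift of the \'etale cover $A'\times Z$. Pushing its structure sheaf forward along the projection to $A'$ yields an equivariant lift $\mathcal{A}'$ of $A'$. We regard it as an abelian scheme and pass to the linear part of the action. Since $A'$ is equivariantly isogenous to $J^2$, the ring $\ZZ_p[G_0]$ acts on $A'[p^\infty]$ through $\Lambda$. By rigidity, the same holds for $\mathcal{A}'[p^\infty]$. Applying \Cref{lem:J}(3) to $\Lie(\mathcal{A}')$ shows that $p=0$ in $R$.
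\end{proof}

\section{Unramified lifts}\label{sec:unramified}

In this final section, we prove \Cref{thm:algebraic} and \Cref{thm:W2}.

\subsection{Projective lifts to the Witt vectors}

\begin{lemma}\label{lem:tame}
Let a group $H$ of order prime to $p$ act linearly on an abelian variety $A$.
\begin{enumerate}[(1)]
\item $A$ lifts with its action to a formal abelian scheme over $W$.
\item If $H$ preserves a principal polarization, then $A$ lifts with its action to an abelian scheme over $W$.
\item Suppose that $A$ lifts with its action to an abelian scheme over a complete local domain of characteristic zero. Then $\Lie(A)\simeq\Lie(A^\vee)$ as representations of $H$.
\end{enumerate}
\end{lemma}

\begin{proof}
The deformation spaces of abelian varieties and of principally polarized abelian varieties are formally smooth over $W$ \cite{Oor71}, and $H$ acts on them. The lifts of an $H$-fixed $W/p^n$-point to $W/p^{n+1}$ form an affine space over $k$ with an affine action of $H$. It has a fixed point by averaging. We thus find an $H$-fixed $W$-point. Each element of $H$ lifts to the corresponding deformation, and these lifts form an action by their uniqueness. This shows (1). In the polarized case, the formal lift and its automorphisms algebraize, showing (2).

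For (3), let $\mathcal{A}$ be the lift. The modules $\Lie(\mathcal{A})$ and $\Lie(\mathcal{A}^\vee)$ are finite free. As $|H|$ is invertible, the multiplicity of each irreducible representation is the same in their generic and special fibers. The generic fiber of $\mathcal{A}$ has an invariant polarization, given by the sum over the orbit of any polarization. It is separable in characteristic zero, and hence identifies the two representations.
\end{proof}

\begin{proof}[Proof of \Cref{thm:algebraic}.]
Let $N$ be as in \Cref{constr:N}. We restrict its action to the subgroup $H=\langle t\rangle\times C$, which has order prime to $p$, and set
\[ X=Q_H\big((N\times N^\vee)^4\big)\,,\qquad Y=Q_H(N^8)\,.\]
By \Cref{prop:Q}, these varieties have trivial canonical bundles and are derived equivalent. By \Cref{lem:tame}(1) and \Cref{prop:Q}(3), $Y$ lifts formally to $W$.

Choose an $H$-invariant polarization $\lambda$ of $N$. Zarhin's trick \cite[Rem.~16.12]{Mil86} provides an isogeny $N^8\to(N\times N^\vee)^4$, built from $\lambda$ and an integer matrix, along which the product polarization descends to a principal polarization. The isogeny is $H$-equivariant, so this principal polarization is $H$-invariant. By \Cref{lem:tame}(2) and \Cref{prop:Q}(3), $X$ lifts to a smooth projective scheme over $W$.

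Suppose that $Y$ lifts to a local ring in which $p$ is not nilpotent. After completing and dividing by a prime ideal not containing $p$, we obtain a lift to a complete local domain of characteristic zero. By \Cref{prop:Q}(4) and \Cref{lem:tame}(3), the Lie algebras of $V_H(N^8)$ and of its dual are isomorphic representations of $H$. The Lie algebras of $Z_H$ and $Z_H^\vee$ are isomorphic, since both are the same permutation representation. As $k[H]$ is semisimple, it follows that $\Lie(N)\simeq\Lie(N^\vee)$. By \Cref{lem:N}, however, the set of eigenvalues of $t$ is $I$ on $\beps\Lie(N)$ and $I^p$ on $\beps\Lie(N^\vee)$. This contradicts \Cref{lem:J}(1).
\end{proof}

\subsection{Lifts modulo $p^2$}

Let $Y$ be a smooth variety over $k$. Since $L_{k/W}\simeq k[1]$, the transitivity triangle of cotangent complexes takes the form
\begin{equation}\label{eq:ob}
\cO_Y[1]\longrightarrow L_{Y/W}\longrightarrow\Omega_Y\xrightarrow{\ \ob(Y)\ }\cO_Y[2]\,.
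\end{equation}
The variety $Y$ lifts to $W/p^2$ if and only if $\ob(Y)=0$, see \cite[\S III.2.1]{Ill71}.

Let $\Delta\colon Y\to Y\times Y$ be the diagonal and $\mathcal{I}$ its ideal sheaf. The universal Atiyah class $\on{at}\colon\Delta_*\cO_Y\to\Delta_*\Omega_Y[1]$ is the class of the extension
\[ 0\to\mathcal{I}/\mathcal{I}^2\to\cO_{Y\times Y}/\mathcal{I}^2\to\Delta_*\cO_Y\to0\,.\]

\begin{lemma}\label{lem:injective}
Let $p$ be odd and $v\colon\Omega_Y\to\cO_Y[2]$ a morphism in $\D^b(Y)$. If $\Delta_*v[1]\circ\on{at}=0$, then $v=0$.
\end{lemma}

\begin{proof}
The complex $\mathcal{K}=L\Delta^*\Delta_*\cO_Y$ has the cohomology sheaves $H^{-n}(\mathcal{K})\simeq\bigwedge^n(\mathcal{I}/\mathcal{I}^2)$. The morphism $\alpha\colon\mathcal{K}\to\Omega_Y[1]$ adjoint to $\on{at}$ induces an isomorphism on $H^{-1}$. By adjunction, our assumption reads $v[1]\circ\alpha=0$.

The exchange of the two factors of $Y\times Y$ fixes $\Delta$, and hence induces an involution of $\mathcal{K}$. It acts on $\mathcal{I}/\mathcal{I}^2$ by $-1$, and thus on $H^{-n}(\mathcal{K})$ by $(-1)^n$. Since $p$ is odd, its $(-1)$-eigenspace is a direct summand $\mathcal{K}^-\subset\mathcal{K}$, with cohomology in the degrees $-1,-3,-5,\dots$. The cone $\mathcal{K}'$ of the restriction $\alpha^-\colon\mathcal{K}^-\to\Omega_Y[1]$ therefore has cohomology only in degrees $\leq-4$. Since $v[1]\circ\alpha^-=0$, the morphism $v[1]$ factors through $\mathcal{K}'$. But $\Hom(\mathcal{K}',\cO_Y[3])=0$ for degree reasons.
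\end{proof}

\begin{proof}[Proof of \Cref{thm:W2}.]
By symmetry, it suffices to show that $\ob(X)=0$ implies $\ob(Y)=0$. By Orlov's theorem \cite{Orl97}, the equivalence has a kernel $P\in\D^b(X\times Y)$. Let $q_X,q_Y$ be the two projections.

With respect to $\Omega_{X\times Y}=q_X^*\Omega_X\oplus q_Y^*\Omega_Y$, the Atiyah class $P\to P\otimes\Omega_{X\times Y}[1]$ has two components $\on{at}_X(P)$ and $\on{at}_Y(P)$. By the functoriality of \eqref{eq:ob}, the components of $\ob(X\times Y)$ are $q_X^*\ob(X)=0$ and $q_Y^*\ob(Y)$. The Atiyah class of $P$ over $k$ is the image of its Atiyah class over $W$, see \cite[\S IV.2.3]{Ill71}, and hence factors through $P\otimes L_{X\times Y/W}[1]$. Its composite with $P\otimes\ob(X\times Y)[1]$ thus vanishes, which means that
\begin{equation}\label{eq:vanishing}
\big(P\otimes q_Y^*\ob(Y)[1]\big)\circ\on{at}_Y(P)=0\quad\text{in }\on{Ext}^3(P,P)\,.
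\end{equation}

Convolution with $P$ is an equivalence $\D^b(Y\times Y)\simeq\D^b(X\times Y)$. It maps $\Delta_*\mathcal{F}$ to $P\otimes q_Y^*\mathcal{F}$, naturally in $\mathcal{F}\in\D^b(Y)$. It maps the extension defining $\on{at}$ to the triangle of first jets of $P$ in the direction of $Y$, and hence maps $\on{at}$ to $\on{at}_Y(P)$, up to a sign. Equation \eqref{eq:vanishing} therefore gives $\Delta_*\ob(Y)[1]\circ\on{at}=0$. By \Cref{lem:injective}, we have $\ob(Y)=0$.
\end{proof}

\begin{remark}
Let $p$ be odd and let $X,Y$ satisfy (1) and (3) of \Cref{thm:main}. By \Cref{thm:W2}, $X$ does not lift to $W/p^2$. The ramification index $2$ in part (2) of \Cref{thm:main} is thus the smallest possible.
\end{remark}

\end{document}
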